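\documentclass[10pt]{amsart}
\usepackage{amsthm, amsfonts, amssymb, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\Ua}{U^{\rm app}}

\title[Instability of linearly stable periodic waves]
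{Nonlinear instability of linearly stable periodic waves \\ for nonlocal dispersive equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{instability; periodic traveling waves; subharmonic perturbations; three-wave resonance; nonlocal}
\subjclass[2020]{35B35, 35Q53, 35B10, 37K45}

\begin{document}

\begin{abstract}
Periodic waves of the Korteweg-de Vries equation with fractional dispersion of order $\alpha$ are known to be orbitally stable under perturbations of any multiple period in the integrable cases $\alpha=1$ and $\alpha=2$. We prove that this fails for every $1<\alpha<2$. Small waves are constrained energy minimizers and are linearly stable, yet a dense set of them are limits, as $t\to-\infty$, of other solutions with a multiple period. For all but countably many small amplitudes, moreover, perturbations that are arbitrarily small in every $H^s(\R)$ change the shape of the wave by a fixed amount on a fixed interval. The results extend to the Whitham equation and to a class of analytic, convex dispersion relations, in which the only exceptions are the Korteweg-de Vries and intermediate long wave equations.
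\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

This paper concerns periodic traveling waves of equations of Korteweg-de Vries (KdV) type,
\begin{equation}\label{E:main}
u_t-\mathcal{M}u_x+(u^2)_x=0,
\end{equation}
and their fate under perturbations that do not share their period. The unknown $u(x,t)$ is real, and $\mathcal{M}$ is the Fourier multiplier with a real, even symbol $m$. We write $\omega(\xi)=\xi m(\xi)$.

Our main example is $m(\xi)=|\xi|^\alpha$. This family joins two completely integrable models, the Benjamin-Ono equation ($\alpha=1$) and the KdV equation ($\alpha=2$). The intermediate long wave equation, $m(\xi)=\xi\coth\xi-1$, is also integrable. Whitham's model of water waves corresponds, in a moving frame, to $m(\xi)=1-\sqrt{(\tanh\xi)/\xi}$.

\medskip

Hur and Johnson \cite{HJ} showed for $m(\xi)=|\xi|^\alpha$ that a nondegenerate local minimizer of the energy at fixed momentum and mass is orbitally stable under perturbations of its own period; see also \cite{NLP}. A wave train is also exposed to {\em subharmonic} perturbations, whose period is a multiple of its own, and to {\em localized} ones. With respect to these it is a saddle of the constrained energy, and the variational argument gives no information. The question of stability beyond the co-periodic class goes back to Benjamin \cite{Ben}; see also \cite{BMR}.

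The evidence so far has suggested that the spectrum of the linearization decides this question. Unstable spectrum leads to nonlinear instability \cite{JLL}. In the other direction, periodic KdV waves are orbitally stable under all subharmonic perturbations \cite{DK}, and Chen, Grant and Pelinovsky \cite{CGP} recently proved the same for the Benjamin-Ono equation. After the linear theory of Rodrigues \cite{Rod}, Bukieda and de Rijk \cite{BR} proved that a KdV solution which starts $H^2(\R)$-close to a periodic wave stays close to the translates of that wave on every bounded interval. These nonlinear stability proofs use an additional conservation law. For other values of $\alpha$, Johnson \cite{J} proved that small waves are spectrally unstable on the line if $1/2<\alpha<1$ and spectrally stable if $\alpha>1$. Their nonlinear stability for $1<\alpha<2$ was left open.

\medskip

We shall prove that nonlinear stability fails throughout $1<\alpha<2$. In Section~\ref{S:linear} we show that small waves $\phi$ are linearly stable, uniformly in the Floquet exponent. In Section~\ref{S:instability} we construct nevertheless, for a dense set of small amplitudes, a subharmonic solution $u$ such that
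\[
\inf_{x_0}\|u(\cdot,t)-\phi(\cdot-x_0)\|\asymp |t|^{-1}\qquad\text{as }t\to-\infty.
\]
Thus, {\em in the range $1\leq\alpha\leq2$, small periodic waves are all stable under subharmonic perturbations if and only if $\alpha=1$ or $\alpha=2$}. For all but countably many small amplitudes there is a spatially quasi-periodic solution of the same kind, and the local stability property of \cite{BR} fails for data that are arbitrarily small in every $H^s(\R)$. The precise statement is Theorem~\ref{T:main}.

The cause is an explosive resonance among three neutral modes of the linearization, whose energies have different signs. The three grow together while the energy and the momentum stay fixed. This mechanism is classical in mechanics and plasma physics \cite{Cherry, CRS}; see \cite{KPS} for a related effect at solitary waves. In Section~\ref{S:triads} we find such resonances on small periodic waves and compute their strength. In a limit it is a positive multiple of
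\[
(\alpha-2)(2^{\alpha+1}-3-\alpha),
\]
whose only positive zeros are the two integrable exponents. The quantity we compute is a five-wave amplitude. The vanishing of such amplitudes is a known test of integrability, applied to equations like \eqref{E:main} in \cite{ZOOC}.

To follow the resonance until the perturbation has a fixed size, we must deal with algebraic growth, a Jordan block at zero frequency, and a loss of derivatives. We combine several known devices: expansions in inverse powers of time \cite{KF}, approximate solutions of high order \cite{Gre}, integration backward from a large time \cite{Mer}, the treatment of phases and slow variables as independent variables \cite{JMR}, and space dependent phase modulation \cite{JNRZ, Rod}.

\medskip

Section~\ref{S:Whitham} extends the results to analytic, convex dispersion relations, including Whitham's. There the instability can be absent at all wave numbers only if $m$ solves a functional equation, whose solutions are the KdV and intermediate long wave symbols.

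\section{Linear stability of small periodic waves}\label{S:linear}

Until Section~\ref{S:Whitham} let $m(\xi)=|\xi|^\alpha$, $1<\alpha<2$. By scaling and Galilean invariance it is enough to consider waves of period $2\pi$ and mean zero. We work in the frame moving at the wave speed $c$, where \eqref{E:main} reads
\begin{equation}\label{E:moving}
u_t=\partial_x(\mathcal{M}u+cu-u^2).
\end{equation}
For $k>0$ put
\[
g(k)=\frac1{m(2k)-m(k)},\qquad h(k)=\frac1{\omega'(k)},\qquad
\cI(k)=\frac{k\omega'(k)}{\omega''(k)}\big(2h(k)-g(k)\big).
\]
We abbreviate $g=g(1)$, $h=h(1)$, $\omega_j=\omega^{(j)}(1)$ and $\br{\xi}=(1+|\xi|^2)^{1/2}$. Apart from the first paragraph of the proof of Lemma~\ref{L:persistent}, we use only the following properties of $m$.
\begin{itemize}
\item[(M1)] $m\in C^1(\R)$ is even, $m(0)=0$, $\omega\in C^2(\R)$, and $\omega''>0$ on $(0,\infty)$.
\item[(M2)] For some $\alpha\geq0$, $m$ is holomorphic and $O(\br{\xi}^\alpha)$ in a sector around $(0,\infty)$, and $m(\xi)\geq C^{-1}\xi^\alpha$ for $\xi\geq1$.
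\item[(M3)] $\cI(1)>0$, $\cI'(1)\neq0$ and $\omega_1\omega_3\neq3\omega_2^2$.
\end{itemize}
By (M1), $m$ is strictly increasing on $[0,\infty)$ and $m(\xi)=o(\xi)$ at the origin. For the fractional symbol, (M3) holds because $\omega_1\omega_3/\omega_2^2=(\alpha-1)/\alpha$ and
\begin{equation}\label{E:Ipower}
\cI(k)=\frac{2^{\alpha+1}-3-\alpha}{\alpha(1+\alpha)(2^\alpha-1)}\,k^{2-\alpha}.
\end{equation}

Bifurcation from a simple eigenvalue, in the algebra with norm $\sum_le^{|l|}|\hat\phi(l)|$, gives smooth, even, steady solutions of \eqref{E:moving} (compare \cite{J, HJ2}),
\begin{equation}\label{E:Stokes}
\phi=\phi_a=2a\cos x+2ga^2\cos2x+O(a^3),\qquad c=-m(1)+2ga^2+O(a^4).
\end{equation}
They are analytic in the small parameter $a=\hat\phi(1)$, and $\phi_{-a}=\phi_a(\cdot+\pi)$. Let
\[
L=\mathcal{M}+c-2\phi,\qquad \cA=\partial_xL,\qquad D=-i\partial_x .
\]
Then $L$ is elliptic and $L\phi'=0$. For $\beta\in\R$ let $L^2_\beta$ and $H^s_\beta$ be the spaces of functions $e^{i\beta x}\tilde z(x)$ with $\tilde z$ of period $2\pi$. The inner product $\br{z,z'}$ is the mean of $z\overline{z'}$, and $\|z\|_{H^s_\beta}=\|\br{D}^sz\|_{L^2_\beta}$.

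As $a\to0$ the span of $1,\phi,\phi'$ tends to that of $1,\cos x,\sin x$. Hence, for small $a>0$,
\begin{equation}\label{E:minimizer}
\br{Lz,z}\geq C^{-1}\|z\|^2_{H^{\alpha/2}_0}\qquad\text{if }z\perp1,\phi,\phi'.
\end{equation}
So $\phi$ is a nondegenerate local minimizer of the energy at fixed momentum and mass. This is the coercivity on which the co-periodic stability theorem of \cite{HJ} rests.

The linearized flow may change the phase of the wave linearly in time. As in \cite{Rod}, we measure only the gradient of the phase. Define
\begin{equation}\label{E:Psi}
\Psi z=\frac{\mathbf{1}_{|D|\leq1/4}(\phi'z)}{\br{\phi',\phi'}},\qquad z_\perp=z-(\Psi z)\phi'.
\end{equation}

\begin{proposition}[Linear stability]\label{P:linear}
For sufficiently small $a>0$, every solution of $z_t=\cA z$ in $H^{\alpha/2}_\beta$ satisfies
\begin{equation}\label{E:linear}
\|\partial_x\Psi z(t)\|_{L^2_\beta}+\|z_\perp(t)\|_{L^2_\beta}\leq C\|z(0)\|_{H^{\alpha/2}_\beta},\qquad t\in\R.
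\end{equation}
The constant is independent of $\beta$ and locally bounded in $a>0$.
\end{proposition}

By Plancherel's theorem the same bound holds for data in $H^{\alpha/2}(\R)$ and for subharmonic data.

\begin{proof}
By symmetry and continuity we may assume $0<\beta\leq1/2$. At $a=0$ the eigenvalues of $\cA$ on $L^2_\beta$ are $i\Omega_0(\beta+l)$, $l\in\Z$, where
\[
\Omega_0(\xi)=\omega(\xi)-m(1)\xi .
\]
The function $\Omega_0$ is odd, is strictly convex on $[0,\infty)$, and vanishes at $0$ and $1$. Therefore
\begin{equation}\label{E:order}
\dots<\Omega_0(\beta-2)<\Omega_0(\beta)<\Omega_0(\beta-1)<\Omega_0(\beta+1)<\Omega_0(\beta+2)<\cdots,
\end{equation}
and the middle three values are separated from the rest uniformly in $\beta$. For small $a$ they give rise to a spectral projection $\Pi$ of rank three, within $O(a)$ of the projection onto the modes $|l|\leq1$. On $\ker\Pi$ the conserved form $\br{Lz,z}$ is thus equivalent to $\|z\|^2_{H^{\alpha/2}_\beta}$. It remains to treat the range of $\Pi$.

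Since $-i\cA$ has a real matrix in the Fourier basis, its spectrum is symmetric about the real axis. If $\beta\geq\beta_0>0$ and $a$ is small, the three eigenvalues of $\cA\Pi$ are therefore imaginary and uniformly separated, and \eqref{E:linear} follows. From now on both $a$ and $\beta$ are small.

We identify $z$ with $\tilde z$, so that $\cA$ becomes a $C^2$ family $\cA_\beta$ of operators on periodic functions. The kernel of $\cA_0$ contains $\phi'$, and its range is orthogonal to $1$ and $\phi$. Moreover
\begin{equation}\label{E:Phi}
-i\partial_\beta\cA_\beta|_{\beta=0}\,\phi'=\Phi:=(\omega'(D)+c-2\phi)\phi'
\end{equation}
is odd, hence orthogonal to $1$ and $\phi$. On the range of $\Pi$ use the coordinates
\[
z_1=\br{z,1},\qquad z_2=\br{z,\phi/a},\qquad z_3=\br{z,\phi'/a}.
\]
At $\beta=0$ the third basis vector is a multiple of $\phi'$, so the first two rows and the third column of the matrix of $\cA_\beta$ vanish. By \eqref{E:Phi}, the entries $(1,3)$ and $(2,3)$ vanish to second order. In the coordinates $(z_1,z_2,\beta z_3)$ the matrix is thus $i\beta\mathsf{M}(\beta,a)$, where $\mathsf{M}$ is continuous up to $\beta=0$ and $a=0$. These coordinates control the left side of \eqref{E:linear}. So it suffices to show that the eigenvalues of $\mathsf{M}$ are real and separated by at least $C^{-1}a$.

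The eigenvalues of $\mathsf{M}(0,0)$ are $-m(1),m'(1),m'(1)$. The first stays simple and real. A number $\sigma$ near $m'(1)$ is an eigenvalue exactly when $L-\sigma\beta D^{-1}$ has a kernel in $L^2_\beta$. The diagonal entries of this operator are
\[
m(\beta)+c-\sigma\quad(l=0),\qquad m(l+\beta)+c-\frac{\sigma\beta}{l+\beta}\quad(l\neq0).
\]
They are bounded away from zero unless $l=\pm1$, the one with $l=0$ being close to $-1/h$. Let $\mathsf{K}$ be the Schur complement on the modes $l=\pm1$. It is a real symmetric matrix, analytic in $\sigma,\beta,a$ and $m(\beta)$, where we regard $m(\beta)$ as an independent small parameter. It is even in $a$, and changing the sign of $\beta$ exchanges the two modes. At $\beta=0$ it annihilates $(1,-1)$, because $L\phi'=0$. In the basis $(1,\pm1)/\sqrt2$, therefore,
\[
\mathsf{K}=\begin{pmatrix}P&\beta R\\ \beta R&\beta^2Q\end{pmatrix}
\]
with $P,Q,R$ analytic and even in both $a$ and $\beta$. At $a=0$ we read them off the diagonal entries. When $\beta=m(\beta)=0$ and $\sigma=m'(1)$, \eqref{E:Stokes} shows that all four entries in the original basis equal $(4h-2g)a^2+O(a^4)$. As $(\sigma,\beta,a)\to(m'(1),0,0)$ we obtain
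\begin{equation}\label{E:PQR}
\begin{gathered}
P=\big(\tfrac12\omega_2+o(1)\big)\beta^2+\big(4(2h-g)+o(1)\big)a^2,\\
Q=\tfrac12\omega_2+o(1),\qquad R=m'(1)-\sigma+O(a^2+\beta^2).
\end{gathered}
\end{equation}
By (M3), $2h>g$. For a large constant $C$, then, $PQ-R^2$ is positive when $|\sigma-m'(1)|\leq C^{-1}(a+\beta)$ and negative when $|\sigma-m'(1)|=C(a+\beta)$. This gives two real eigenvalues with the required separation.
\end{proof}

\section{Existence of explosive triads}\label{S:triads}

A {\em mode} with exponent $\xi\in\R\setminus\Z$ and frequency $\Omega\in\R$ is a nonzero smooth $w\in L^2_\xi$ such that $\cA w=i\Omega w$. Three modes form a {\em triad} if
\[
\xi_1+\xi_2+\xi_3\in\Z\qquad\text{and}\qquad\Omega_1+\Omega_2+\Omega_3=0.
\]
Their {\em actions} and their {\em coupling} are
\[
J_j=\br{D^{-1}w_j,w_j}\qquad\text{and}\qquad\Gamma=\br{w_1w_2w_3,1}.
\]
We call the triad {\em explosive} if $J_1,J_2,J_3>0$ and $\Gamma\neq0$.

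For a triad we write $\xi=(\xi_1,\xi_2)$ and $\Omega=(\Omega_1,\Omega_2)$. Let
\[
\mathcal{N}=\{\pm(1,0),\pm(0,1),\pm(1,1)\}.
\]
The triad is {\em isolated to order $d$} if the following holds for all $n\in\Z^2$ with $0<\max|n_j|\leq d$: the number $n\cdot\xi$ is not an integer, and the kernel of $\cA-in\cdot\Omega$ in $L^2_{n\cdot\xi}$ is one dimensional if $n\in\mathcal{N}$ and trivial otherwise.

\begin{proposition}[Explosive triads]\label{P:triads}
There are arbitrarily small $a_0>0$, an open set $\cC\subset\R^2$ and an analytic surjection $a:\cC\to(0,a_0)$ such that, for $\xi\in\cC$, the wave $\phi_{a(\xi)}$ has an explosive triad with exponents $\xi_1,\xi_2,2-\xi_1-\xi_2$. The triad depends analytically on $\xi$. Moreover:
\begin{itemize}
\item[(T1)] for each $d$, it is isolated to order $d$ on an open and dense subset of $\cC$;
\item[(T2)] all but countably many level sets of $a$ contain a point where it is isolated to every order.
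\end{itemize}
\end{proposition}

We begin with the modes. For a number $\xi\notin\Z$, the eigenvalue $i\Omega_0(\xi)$ is simple by \eqref{E:order}. It continues analytically to an eigenvalue $i\Omega(\xi,a)$, even in $a$, with mode $e^{i\xi x}\sum_lb_le^{ilx}$, where $b_0=1$. The coefficients solve
\[
\Big(m(\xi+l)+c-\frac{\Omega}{\xi+l}\Big)b_l=2\sum_{l'}\hat\phi(l-l')b_{l'}.
\]
Put
\[
p(\xi)=\frac{\xi-1}{\omega(\xi-1)-\omega(\xi)+\omega(1)},\qquad
q(\xi)=\frac{2-\xi}{\omega(2-\xi)+\omega(\xi)-2\omega(1)}.
\]
At $a=0$ the factors on the left for $l=-1,1,-2$ are $1/p(\xi)$, $1/p(-\xi)$, $1/q(\xi)$. Hence $b_l=O(a^3)$ for $|l|\geq3$, and
\begin{gather}
b_{\mp1}=2ap(\pm\xi)+O(a^3),\qquad b_{-2}=2a^2q(\xi)\big(g+2p(\xi)\big)+O(a^4),\notag\\
\Omega(\xi,a)=\Omega_0(\xi)+a^2\xi\big(2g-4p(\xi)-4p(-\xi)\big)+O(a^4).\label{E:shift}
\end{gather}
Now let $\xi_1+\xi_2+\xi_3=2$, and write $p_j=p(\xi_j)$, $q_j=q(\xi_j)$. Then
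\begin{equation}\label{E:Gamma}
J_j=\frac1{\xi_j}+O(a^2),\qquad\Gamma=2a^2\gamma+O(a^3),\qquad
\gamma=\sum_jq_j(g+2p_j)+2\sum_{i<j}p_ip_j.
\end{equation}
At $a=0$ the three modes form a triad when
\[
F_0(\xi):=\omega(\xi_1)+\omega(\xi_2)+\omega(\xi_3)-2\omega(1)=0.
\]
Write $\xi_1=1+\eta_1$, $\xi_2=1+\eta_2$ and $\xi_3=\kappa=-\eta_1-\eta_2$. By the implicit function theorem, the zero set of $F_0$ contains an arc $\cC_0$, parametrized by small $\eta_1>0$, on which
\[
\kappa=(b+o(1))\eta_1^2,\qquad b:=\omega_2/\omega_1>0.
\]
All three exponents are positive there, so the arc is analytic.

\begin{lemma}[Strength of the resonance]\label{L:coupling}
As $\eta_1\to0$ along $\cC_0$,
\[
\gamma\to-\frac{\omega_2}{\omega_1^2}\,\cI'(1)\qquad\text{and}\qquad
\sum_j\xi_j\big(2g-4p(\xi_j)-4p(-\xi_j)\big)\to4(2h-g).
\]
\end{lemma}

For the fractional symbol, by \eqref{E:Ipower}, the first limit equals
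\[
\frac{(\alpha-2)(2^{\alpha+1}-3-\alpha)}{(1+\alpha)^2(2^\alpha-1)}.
\]

\begin{proof}
Let $\rho=-\eta_1\eta_2$, so that $\kappa/\rho\to b$. Since $\omega(\kappa)=o(\kappa^2)$, the equation $F_0=0$ gives
\[
\omega_1\kappa=\omega_2\rho+\tfrac12\omega_2\kappa^2-\tfrac12\omega_3\rho\kappa+\tfrac1{12}\omega_4\rho^2+o(\rho^2).
\]
Taylor's formula now yields, for $j=1,2$,
\begin{align*}
p_j&=-h+\tfrac12hb\eta_j+o(\eta_1),&
\omega_2q_j&=\frac1{\eta_j^2}-\frac1{\eta_j}-\frac{\omega_4}{12\omega_2}+o(1),\\
q_3&=g+\tfrac12\kappa g\big(g\omega'(2)-1\big)+o(\kappa),&
\omega_2p_3&=-\frac1\rho+b-\frac{b\omega_3}{2\omega_2}+\frac{\omega_4}{12\omega_2}+o(1).
\end{align*}
We have $\eta_1^{-1}+\eta_2^{-1}=\kappa/\rho$ and $\eta_1^{-2}+\eta_2^{-2}=2/\rho+\kappa^2/\rho^2$. Hence $\kappa p_3\to-h$ and
\[
q_1+q_2+2p_3\to h\Big(1+b-\frac{\omega_3}{\omega_2}\Big),\qquad
\eta_1(q_1+p_3)\to\frac{b-1}{\omega_2}.
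\]
We regroup \eqref{E:Gamma} so that every term has a limit:
\begin{align*}
\gamma&=(g+2p_2)(q_1+q_2+2p_3)+2(p_1-p_2)(q_1+p_3)+2(q_3-g)p_3+gq_3+2p_1p_2\\
&\to h(g-2h)\Big(1+b-\frac{\omega_3}{\omega_2}\Big)+2h^2b+g^2+hg-hg^2\omega'(2).
\end{align*}
Since $h'(1)=-hb$ and $hg'(1)=g^2+hg-hg^2\omega'(2)$, this is $-\omega_2\omega_1^{-2}\cI'(1)$.

For the second limit, note that $p(-\xi_j)\to g$ for $j=1,2$, while $\kappa p(\pm\kappa)\to\mp h$.
\end{proof}

\begin{lemma}[No other resonance persists]\label{L:persistent}
Let $l\in\Z$ and $n\in\Z^2\setminus\{0\}$. If
\begin{equation}\label{E:persistent}
\Omega_0(l+n\cdot\xi)=n_1\Omega_0(\xi_1)+n_2\Omega_0(\xi_2)
\end{equation}
on an open subarc of $\cC_0$, then $n\in\mathcal{N}$.
\end{lemma}

\begin{proof}
We first show that \eqref{E:persistent} holds on all of $\cC_0$. Let $\zeta=l+n\cdot\xi$, and let a dot denote $d/d\eta_1$. We have $\dot\zeta\neq0$ on the closure in $\cC_0$ of any subarc where \eqref{E:persistent} holds. Indeed, otherwise
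\[
n_1\dot\xi_1+n_2\dot\xi_2=0=n_1\dot\xi_1\Omega_0'(\xi_1)+n_2\dot\xi_2\Omega_0'(\xi_2),
\]
which forces $n=0$. The identity continues analytically as long as $\zeta\neq0$. It cannot hold up to a simple zero of $\zeta$, because $|\zeta|^{1+\alpha}$ would then agree on one side with an analytic function, and $\alpha\notin\Z$.

Now write $\zeta=l'+\eta$, where $l'\in\Z$ and $\eta=n_1\eta_1+n_2\eta_2$, and let $\eta_1\to0$. We get $\Omega_0(l')=0$. After changing the signs of $l$ and $n$ if necessary, $l'$ is $0$ or $1$.

If $l'=0$, the terms of first order give $\omega_1(n_1-n_2)=0$. Then \eqref{E:persistent} reads $\Omega_0(n_1\kappa)=n_1\Omega_0(\kappa)$, that is, $m(n_1\kappa)=m(\kappa)$. Hence $n=\pm(1,1)$.

If $l'=1$, then
\[
\tfrac12\omega_2(\eta^2-n_1\eta_1^2-n_2\eta_2^2)+\tfrac16\omega_3(\eta^3-n_1\eta_1^3-n_2\eta_2^3)=O(\eta_1^4).
\]
Insert $\eta_2=-\eta_1-\kappa$ and put $j=n_1-n_2$. The terms of second order give $n_1+n_2=j^2$, so $2n_2=j^2-j$. Those of third order then give
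\[
(j^3-j)\big(\tfrac16\omega_3-\tfrac12b\omega_2\big)=0.
\]
By (M3), $|j|\leq1$. Hence $n=(1,0)$ or $n=(0,1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:triads}]
By Lemma~\ref{L:coupling} and (M3), there is $\xi^0\in\cC_0$ at which $\gamma\neq0$ and the coefficient of $a^2$ in $\sum_j\Omega(\xi_j,a)$ is positive; see \eqref{E:shift}. Near $\xi^0$, the equation $\sum_j\Omega(\xi_j,a)=0$ is therefore equivalent to
\[
a^2=-F_0(\xi)G(\xi),
\]
with $G$ analytic and positive. The function $F_0$ is strictly convex where $\xi_1,\xi_2,\xi_3>0$. Let $\cC$ be a small open cap cut from the convex set $\{F_0<0\}$ by a line parallel to the tangent at $\xi^0$. On $\cC$ the pair $(\xi_1,a)$ is a system of local analytic coordinates, and $a\to0$ at the curved part of the boundary. The triads are explosive by \eqref{E:Gamma}. The isolation condition holds for $n\in\mathcal{N}$ because the three eigenvalues are simple.

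Fix $n\notin\mathcal{N}\cup\{0\}$. The lines $n\cdot\xi\in\Z$ cut $\cC$ into finitely many convex pieces. A line through a point of $\cC$ meets the straight part of the boundary at most once, so each piece is adjacent to a subarc of $\cC_0$. On a piece, $\cA-in\cdot\Omega:H^{1+\alpha}_{n\cdot\xi}\to L^2_{n\cdot\xi}$ is an analytic family of Fredholm operators of index zero. By Lemma~\ref{L:persistent} it is invertible at some point of the adjacent subarc, hence at some point of the piece. The set where it is not invertible is therefore, locally, the zero set of a nontrivial analytic function. The same is true of the lines $n\cdot\xi\in\Z$. This proves (T1).

A nontrivial analytic function of $(\xi_1,a)$ on a rectangle vanishes identically on at most countably many segments $a=\text{const}$, and it has at most countably many zeros on each of the others. Countably many such functions account for all $n$. This proves (T2).
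\end{proof}

\section{Instability of constrained energy minimizers}\label{S:instability}

We can now state the main result.

\begin{theorem}[Nonlinear instability]\label{T:main}
Let $1<\alpha<2$ and $s\in\mathbb{N}$. There are $a_0>0$ and a countable set $\mathcal{E}\subset(0,a_0)$ such that the waves $\phi=\phi_a$, $0<a<a_0$, satisfy \eqref{E:minimizer} and \eqref{E:linear}, and the following hold.
\begin{itemize}
\item[(1)] {\em Subharmonic perturbations.} For every open interval $I\subset(0,a_0)$ and every sufficiently large integer $N$, there are $a\in I$ and a classical solution $u$ of \eqref{E:moving}, of period $2\pi N$ in $x$ and defined for all sufficiently negative $t$, such that
\begin{equation}\label{E:ancient}
\|u(\cdot,t)-\phi\|_{W^{s,\infty}}\leq\frac C{|t|},\qquad
\inf_{x_0}\|u(\cdot,t)-\phi(\cdot-x_0)\|_{L^2(0,2\pi N)}\geq\frac1{C|t|}.
\end{equation}
\item[(2)] {\em Quasi-periodic perturbations.} For every $a\in(0,a_0)\setminus\mathcal{E}$ there is a solution, quasi-periodic in $x$, which satisfies \eqref{E:ancient} with $L^\infty(\R)$ in place of $L^2(0,2\pi N)$.
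\item[(3)] {\em Localized perturbations.} For every $a\in(0,a_0)\setminus\mathcal{E}$ there are $\varepsilon_0>0$, times $t_j>0$ and solutions $u_j\in\phi+C([0,t_j];H^\infty(\R))$ such that $u_j(\cdot,0)-\phi\to0$ in every Sobolev space $H^{s'}(\R)$, while
\[
\inf_{x_0}\|u_j(\cdot,t_j)-\phi(\cdot-x_0)\|_{L^2(-2\pi,2\pi)}\geq\varepsilon_0.
\]
\end{itemize}
\end{theorem}

Periodic waves are orbitally stable under perturbations of any fixed multiple period when $\alpha=2$, in $H^2$ \cite{DK} (see also \cite{BR}), and when $\alpha=1$, in $H^1$ \cite[Theorem~2]{CGP}. Together with (1), this gives the following.

\begin{corollary}[Stability and integrability]
Let $1\leq\alpha\leq2$. There is an $s\geq0$ such that all sufficiently small waves are orbitally stable in $H^s_{per}([0,2\pi N])$ for every $N$ if and only if $\alpha\in\{1,2\}$.
\end{corollary}

\begin{remark}[Scope]\rm
The theorem concerns small amplitudes. It does not decide the stability of a prescribed wave for a prescribed $N$, when there may be no exact resonance. We do not know whether $\mathcal{E}$ can be taken empty.
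\end{remark}

Since $\phi$ is even and \eqref{E:moving} is invariant under $(x,t)\mapsto(-x,-t)$, we shall construct solutions that approach $\phi$ as $t$ increases. Fix $\xi\in\cC$ and its triad. After multiplying the modes by constants, we may assume
\begin{equation}\label{E:normal}
J_1=J_2=J_3=2i\overline\Gamma.
\end{equation}
This is where we use that the triad is explosive.

One construction serves for all three parts. Let $\T=\R/2\pi\Z$ and $\cX=\T\times\T^2\times\R$, with variables $(y,\theta,X)$, and regard $\phi$ as a function of $y$. For $0\leq\epsilon\leq1$ put
\[
\bd_0=\partial_y+\xi\cdot\partial_\theta,\qquad\bd=\bd_0+\epsilon\partial_X,\qquad\bD_0=-i\bd_0,\qquad\bD=-i\bd,
\]
and
\[
\cR(U)=U_t+\Omega\cdot\partial_\theta U-\bd\big(m(\bD)U+cU-U^2\big).
\]
If $U-\phi\in H^\infty(\cX)$ and $\cR(U)=0$, then for each $\theta^0\in\T^2$
\begin{equation}\label{E:restrict}
u(x,t)=U(x,\xi x+\Omega t+\theta^0,\epsilon x,t)
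\end{equation}
solves \eqref{E:moving}. The operator $\bd\,m(\bD)$ is a skew-adjoint multiplier. So the energy method shows, as for the inviscid Burgers equation, that $\cR(U)=0$ is locally solvable in $\phi+H^\infty(\cX)$ in both time directions, and that solutions continue while their $W^{1,\infty}$ norm is bounded.

The modes lift to functions on $\T^3$,
\[
W_j=w_j(y)e^{i(\theta_j-\xi_jy)}\quad(j=1,2),\qquad
W_3=w_3(y)e^{-i(\theta_1+\theta_2-\xi_1y-\xi_2y)}.
\]
With the normalization \eqref{E:normal}, their amplitudes obey $\partial_tA_1=-\overline{A_2A_3}$ and its cyclic permutations, to leading order. We start from the solution
\[
A_1=A_2=A_3=1/\tau,\qquad\tau:=t+X^2.
\]

Consider families of real functions $V$ on $\cX\times[1,T]$, indexed by $T\geq1$ and $0\leq\epsilon\leq T^{-5/4}$, which are trigonometric polynomials in $\theta$ of bounded degree. We write $V\in\cP^\mu$ if
\[
\|(t\partial_t)^i(\sqrt t\,\partial_X)^j\partial_y^lV(t)\|_{L^2(\cX)}\leq C_{ijl}\,t^{1/4-\mu}\qquad\text{for all }i,j,l,
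\]
with constants independent of $T$ and $\epsilon$. For example, $1/\tau\in\cP^1$. By Sobolev's inequality in the variable $X/\sqrt t$, the same derivatives are $O(t^{-\mu})$ pointwise, and so are the $L^1$ norms of their Fourier transforms. Since $\epsilon\leq t^{-5/4}$,
\begin{equation}\label{E:rules}
\cP^\mu\cP^{\mu'}\subset\cP^{\mu+\mu'},\qquad\partial_t\cP^\mu\subset\cP^{\mu+1},\qquad
\epsilon\partial_X\cP^\mu\subset\cP^{\mu+7/4}.
\end{equation}
Integration from $t$ to $T$ maps $\cP^{\mu+1}$ to $\cP^\mu$ if $\mu>1/4$.

\begin{lemma}[Approximate solutions]\label{L:approx}
For every $\mu$ there is $d(\mu)\geq2$, depending only on $\mu$, with the following property. If the triad is isolated to order $d(\mu)$, then there is
\[
\Ua\in\phi+\tau^{-1}U_1+\cP^{4/3},\qquad U_1=2\operatorname{Re}(W_1+W_2+W_3)+\psi_1\phi',
\]
such that $\cR(\Ua)\in\cP^\mu$. The real constant $\psi_1$ is independent of $\mu$. It is defined and continuous on the set of $\xi$ where the triad is isolated to order two.
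\end{lemma}

\begin{proof}
{\em Step 1: solvability.} Let $\cL=\Omega\cdot\partial_\theta-\bd_0(m(\bD_0)+c-2\phi)$. For real $F\in C^\infty(\T^3)$ define $\ell(F)\in\mathbb{C}^3\times\R^2$ by
\[
\ell_j(F)=J_j^{-1}\br{F,\bD_0^{-1}W_j}\quad(j\leq3),\qquad\ell_4(F)=\br{F,1},\qquad\ell_5(F)=\br{F,\phi},
\]
with means over $\T^3$. Suppose that $\ell(F)=0$ and that the degree of $F$ in $\theta$ does not exceed the order of isolation. We claim that for each $\sz\in\mathbb{C}^3\times\R^2$ the problem
\begin{equation}\label{E:cell}
\cL Z+\sigma\phi'=F,\qquad\ell(Z)=\sz,\qquad\br{Z,\phi'}=0
\end{equation}
has a solution $(Z,\sigma)\in C^\infty(\T^3)\times\R$, linear and continuous in $(F,\sz)$, with $\deg Z\leq\max(1,\deg F)$. The number $\sigma$ depends only on $\sz_4$, $\sz_5$ and the $\theta$-mean of $F$.

On the harmonic $e^{in\cdot\theta}$, $n\neq0$, the operator $\cL$ acts as $-iD(L-(n\cdot\Omega)D^{-1})$ acts on $L^2_{n\cdot\xi}$. The second factor is self-adjoint and elliptic, so the Fredholm alternative applies. On the harmonic $n=0$ write $F=-G'$, where $G\perp\phi'$. We need $LZ-G=\sigma\phi+\text{const}$. The component of $Z$ in $\operatorname{span}\{1,\phi,\phi'\}$ is prescribed. By \eqref{E:minimizer} we can choose the rest so that $LZ-G$ lies in this span, and $LZ-G$ is automatically orthogonal to $\phi'$. This proves the claim.

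\smallskip
{\em Step 2: the effect of a correction.} For $\psi=\psi(X,t)$ let $\cT_\psi$ be the substitution $y\mapsto y+\psi$. We seek $\Ua=\cT_\psi(\phi+V)$ with
\[
\psi\in\cP^1,\qquad V\in V_1+\cP^{5/3},\qquad V_1:=2\tau^{-1}\operatorname{Re}(W_1+W_2+W_3).
\]
By Taylor's formula, $\cT_{\pm\psi}-1$ maps $\cP^\mu$ to $\cP^{\mu+1}$. It thus suffices to make $R:=\cT_{-\psi}\cR(\Ua)$ small. We have
\[
R=V_t+\psi_t(\phi'+V_y)+\cL V+\bd_0(V^2)-\cT_{-\psi}\mathcal{S}(\Ua),
\]
where
\[
\mathcal{S}(U)=i\big(\omega(\bD)-\omega(\bD_0)\big)U+\epsilon\partial_X(cU-U^2).
\]
The multiplier in $\mathcal{S}$ annihilates $\phi$ and maps $\cP^\mu$ to $\cP^{\mu+7/4}$. Since $\omega\in C^2$, it equals $\epsilon\partial_X\omega'(\bD_0)$ up to an operator from $\cP^\mu$ to $\cP^{\mu+7/2}$.

Let $\mu\geq5/3$. Add $Z\in\cP^\mu$ to $V$ and $\chi\in\cP^{\max(1,\mu-1)}$ to $\psi$, and put $\sigma=\chi_t$. Then $\Ua$ changes by $\chi\phi'+\cP^\mu$. Hence $\cT_{-\psi}\mathcal{S}(\Ua)$ changes by $\epsilon\chi_X\Phi+\cP^{\mu+7/4}$, with $\Phi$ as in \eqref{E:Phi}. By \eqref{E:rules}, $R$ changes by
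\begin{equation}\label{E:change}
(\cL Z+\sigma\phi')-\epsilon\chi_X\Phi+\big(Z_t+\sigma\partial_yV_1+2\bd_0(V_1Z)\big)+\cP^{\mu+5/3}.
\end{equation}
Note that $\ell(\Phi)=0$. We use two kinds of corrections. Unless stated otherwise, $\chi=-\int_t^T\sigma\,dt'$.

(A) Let $F\in\cP^\mu$, $\mu\geq2$, and $\ell(F)=0$. Solving \eqref{E:cell} with $\sz=0$, we change $R$ by $F-\epsilon\chi_X\Phi+\cP^{\mu+1}$. The middle term lies in $\cP^{\mu+3/4}$ and in $\ker\ell$, so a second correction of the same kind removes it. Altogether $R$ changes by $F+\cP^{\mu+1}$. As $\ell$ has a right inverse, it follows that if $R\in\cP^\mu$ and $\ell(R)\in\cP^{\mu'}$, where $\mu\leq\mu'\leq\mu+1$, then we can achieve $R\in\cP^{\mu'}$.

(B) Let $\sz(X,t)\in\cP^\mu$, and solve \eqref{E:cell} with $F=0$. Then $\ell(R)$ changes by
\[
\sz_t+\tau^{-1}\sB\sz+\cP^{\mu+5/3},
\]
where $\sB$ is a constant, real-linear map. Its last two rows vanish, because
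\begin{equation}\label{E:neutral}
\br{|w_j|^2,\phi'}=-\operatorname{Re}\br{\cA w_j,w_j}=0.
\end{equation}
By \eqref{E:normal}, its block on $\mathbb{C}^3$ is $\sz\mapsto(\bar\sz_2+\bar\sz_3,\bar\sz_3+\bar\sz_1,\bar\sz_1+\bar\sz_2)$. So $\sB$ is diagonalizable, with eigenvalues $0,\pm1,\pm2$.

\smallskip
{\em Step 3: the first terms.} Below, the $F_i$ are functions on $\T^3$. For $V=V_1$ and $\psi=0$,
\[
R\in\tau^{-2}F_1+\epsilon X\tau^{-2}F_2+\cP^{15/4}.
\]
Here $F_2$ has zero $\theta$-mean, and $\ell(F_1)=0$ by \eqref{E:normal} and \eqref{E:neutral}. Solve \eqref{E:cell} with $F=-\tau^{-2}F_1$ and $\sz=0$, and take for $\chi$ the primitive of $\sigma$ that is a multiple of $1/\tau$. By \eqref{E:change}, now
\[
R\in\tau^{-3}F_3+\epsilon X\tau^{-2}F_4+\cP^{11/3},\qquad\ell_4(F_4)=\ell_5(F_4)=0.
\]
The equation $\sz_t+\tau^{-1}\sB\sz=-\tau^{-3}\ell(F_3)-\epsilon X\tau^{-2}\ell(F_4)$ has a solution
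\[
\sz=\tau^{-2}(\sz^0+\sz^1\log\tau)+\epsilon X\tau^{-1}(\sz^2+\sz^3\log\tau)\in\cP^{5/3}
\]
with constant vectors $\sz^i$, whose last two components are multiples of $\tau^{-2}$. Apply (B), again with $\chi$ a multiple of $1/\tau$. This gives $R\in\cP^{8/3}$ and $\ell(R)\in\cP^{10/3}$. At this point $\psi=\psi_1/\tau$, and we have used isolation only to order two. By (A) we achieve $R\in\cP^{10/3}$.

\smallskip
{\em Step 4: iteration.} Suppose $R\in\cP^{\mu+1}$ with $\mu\geq7/3$. Put
\[
\sz(X,t)=\int_t^T\Big(\frac{t'+X^2}{t+X^2}\Big)^{\sB}\ell(R)(X,t')\,dt',
\]
so that $\sz_t+\tau^{-1}\sB\sz=-\ell(R)$. The kernel and its images under powers of $\sqrt t\,\partial_X$ are $O((t'/t)^2)$. Since $\mu>9/4$, it follows that $\sz\in\cP^\mu$. After (B), we have $R\in\cP^{\mu+3/4}$ and $\ell(R)\in\cP^{\mu+5/3}$. After (A), we have $R\in\cP^{\mu+5/3}$.

Each round thus gains $2/3$ in the exponent and multiplies the degree in $\theta$ by at most four. All corrections to $\psi$ after $\psi_1/\tau$ lie in $\cP^{4/3}$. This proves the lemma.
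\end{proof}

To pass to exact solutions we need norms adapted to the conserved quantities of the linearized flow. Let $\nu=(l,n,\lambda)\in\Z\times\Z^2\times\R$ be dual to $(y,\theta,X)$, and let $\zeta=l+n\cdot\xi+\epsilon\lambda$ be the symbol of $\bD$. We let $L$, $\cA$ and \eqref{E:Psi} act on functions on $\cX$ by replacing $D$ with $\bD$. For fixed $(n,\lambda)$ these are the operators of Section~\ref{S:linear} on $L^2_\beta$, with $\beta=n\cdot\xi+\epsilon\lambda$. In particular Proposition~\ref{P:linear} applies.

Put $r_1=1+3\alpha/2$, and choose an integer $j$ such that $r:=(j-1)(1+\alpha)\geq r_1+s+5$. Let $\sW$ and $\Theta$ be the multipliers with symbols $\br{\zeta}^{r_1}\br{\nu}^r$ and $\br{(n,\lambda)}^r$. Define
\[
\|z\|=\|\sW z\|_{L^2(\cX)},\qquad|f|_M=\int\br{\nu}^Md|\hat f|,\qquad
S=(\cA^*)^jL\cA^j+\Theta^2\cA^*L\cA.
\]
Here $\hat f$ may be a measure. With respect to the inner product $(\cdot,\cdot)$ of $L^2(\cX)$, the operator $S$ is symmetric and $S\cA$ is skew-symmetric. In the next two lemmas, constants are independent of $\epsilon\in[0,1]$ and locally uniform in $\xi\in\cC$.

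\begin{lemma}[Weighted estimates]\label{L:weights}
Let $M$ be large and $a_0$ small, depending on $r$. Let $z,z',f$ be real, put $[f]=\min(|f|_M,\|f\|)$, and let $\hat\psi$ be supported in $|\zeta|\leq1/4$. Then, for every $k\geq0$,
\begin{itemize}
\item[(E1)] $\|fz\|+\|\br{\bD}^{-1}(f\,\bd z)\|\leq C[f]\|z\|$;
\item[(E2)] $\|\br{\bD}^k[\cA,\psi]f\|\leq C_k|f|_{M+k}\|\bd\psi\|$ and $\|\Psi z\|\leq C_k\|\br{\bD}^{-k}z\|$;
\item[(E3)] $|(Sz,z')|\leq C\|z\|\|z'\|$ and $|(Sz,f\,\bd z)|\leq C[f]\|z\|^2$;
\item[(E4)] $\|z\|^2\leq C|(Sz,z)|+C\|\Theta z\|_{L^2}^2$.
\end{itemize}
\end{lemma}

The proof is given in Appendix~\ref{S:appendix}.

\begin{lemma}[Exact solutions]\label{L:exact}
For every $K$ there are $\mu$ and $T_1$ with the following property. Let $T_1\leq T_0\leq T$ and $v\in C^1([T_0,T];H^\infty(\cX))$, and put $R=\cR(\phi+v)$. Suppose that
\[
|v|_{M+2}\leq K/t\qquad\text{and}\qquad\|R\|+\|R_y\|\leq t^{-\mu}.
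\]
Then the solution of $\cR(U)=0$ with $U(T)=\phi+v(T)$ exists on $[T_0,T]$, and $\|U-\phi-v\|\leq t^{-3}$.
\end{lemma}

\begin{proof}
We remove the term $\Omega\cdot\partial_\theta$ by a translation in $\theta$, which affects none of the norms. Let $\mu\geq6$. The constants $C$ below do not depend on $\mu$. The error $e=U-\phi-v$ solves
\[
e_t=\cA e-2\bd(ve)-\bd(e^2)-R,\qquad e(T)=0.
\]
We argue on the largest interval ending at $T$ on which $\|e\|\leq t^{3-\mu}$.

Proposition~\ref{P:linear} does not control the phase of $e$. We therefore measure this phase along the translates of $\phi+v$. For $T_1$ large, a Neumann series defines $z$ by
\[
e=z+\psi v_y,\qquad\psi:=\Psi z,
\]
and $\|z\|+\|\psi\|\leq C\|e\|$. Thus $e=z_\perp+\psi Y$, where $Y=\phi'+v_y$ solves $Y_t=\cA Y-2\bd(vY)+R_y$. Substituting, and using $\cA z=\cA z_\perp+[\cA,\psi]\phi'$, we find
\[
z_t=\cA z+G,\qquad G=-2(v+e)\bd z_\perp+G_1,
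\]
where
\[
G_1=-2(\bd v)z_\perp+[\cA,\psi]v_y-2(\bd\psi)vY-\psi_tv_y-2e\,\bd(\psi Y)-\psi R_y-R.
\]
The undifferentiated phase now appears only multiplied by $e$ or $R_y$. Put
\[
E=\|\bd\psi\|+\|z_\perp\|,\qquad H(t)=\int_t^T\Big(\frac{E(t')}{t'}+t'^{-\mu}\Big)dt'.
\]
Since $\|e\|^2\leq t^{-\mu}$, (E1) and (E2) give
\[
\|G_1\|+\|\br{\bD}^{-1}G\|\leq C|H'|+C\|\psi_t\|/t.
\]
Also $\psi_t=\Psi(\cA z_\perp+[\cA,\psi]\phi'+G)$. For $T_1$ large, (E2) therefore yields
\begin{equation}\label{E:G}
\|\psi_t\|\leq C(E+t^{-\mu}),\qquad\|G_1\|+\|\br{\bD}^{-1}G\|\leq C|H'|.
\end{equation}

We estimate a weak norm first. Since $r_1-1\geq\alpha/2$, Duhamel's formula, Proposition~\ref{P:linear} and \eqref{E:G} give
\begin{equation}\label{E:low}
\|\bd\psi\|+\|\Theta z_\perp\|_{L^2}\leq CH.
\end{equation}
For the strong norm, note that $\cA(\psi\phi')=[\cA,\psi]\phi'$. So (E2) implies
\[
|(S(\psi\phi'),z')|\leq C\|\bd\psi\|\|\Theta z'\|_{L^2},\qquad|(S(\psi\phi'),\psi\phi')|\leq C\|\bd\psi\|^2.
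\]
With (E4) and \eqref{E:low} this gives $E^2\leq C|(Sz,z)|+CH^2$. With (E3) and \eqref{E:G} it gives
\[
\Big|\frac d{dt}(Sz,z)\Big|=2\big|(Sz_\perp,G)+(S(\psi\phi'),G)\big|\leq CE|H'|.
\]
Integrating from $T$ and taking the supremum over $[t,T]$, we obtain $E\leq C_0H$, where $C_0$ is independent of $\mu$. Hence
\[
-H'\leq C_0H/t+t^{-\mu},\qquad H(T)=0.
\]
Now fix $\mu\geq C_0+6$. Then
\[
H(t)\leq t^{-C_0}\int_t^\infty t'^{\,C_0-\mu}\,dt'\leq t^{1-\mu}.
\]
By \eqref{E:G}, $\|\psi\|\leq Ct^{2-\mu}$. So $\|e\|\leq Ct^{2-\mu}\leq\frac12t^{3-\mu}$ if $T_1$ is large. Since $\|\cdot\|$ controls the $W^{1,\infty}$ norm, the solution and the bound extend to $[T_0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Take $a_0$ in Proposition~\ref{P:triads} small enough for \eqref{E:minimizer}, Proposition~\ref{P:linear} and Lemma~\ref{L:weights}. Let the triad at $\xi\in\cC$ be isolated to order two. Choose
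\[
K\geq1+\sup_{t\geq1}t\,|\tau^{-1}U_1|_{M+2},
\]
and let $\mu$ be given by Lemma~\ref{L:exact}. The same $K$ and $\mu$ serve in a neighborhood of $\xi$. Call $\xi$ {\em admissible} if, for some such choice, its triad is isolated to order $d(\mu+1)$. By (T1), every nonempty open subset of $\cC$ contains a disc of admissible points. By (T2), every amplitude outside a countable set $\mathcal{E}$ equals $a(\xi)$ for an admissible $\xi$.

Let $\xi$ be admissible, and take $\Ua$ from Lemma~\ref{L:approx} with $\cR(\Ua)\in\cP^{\mu+1}$. It meets the hypotheses of Lemma~\ref{L:exact} for all large $T_0$, independently of $T$ and $\epsilon$. We obtain exact solutions $U_T$ on $[T_0,T]$ with
\begin{equation}\label{E:expansion}
|U_T-\phi-\tau^{-1}U_1|_{r-3}\leq Ct^{-4/3}.
\end{equation}

First take $\epsilon=0$. Then $X$ is a parameter, and we set $X=0$. By \eqref{E:expansion}, the equation and the Arzel\`a-Ascoli theorem, a subsequence of $U_T$ converges as $T\to\infty$ to a classical solution on $\T^3\times[T_0,\infty)$. Through \eqref{E:restrict} it gives a quasi-periodic solution of \eqref{E:moving} with
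\[
u=\phi+\frac1t\Big(2\operatorname{Re}\sum_jw_je^{i\Omega_jt}+\psi_1\phi'\Big)+O(t^{-4/3})\qquad\text{in }W^{s,\infty}(\R).
\]
By isolation to order two, the numbers $0,\pm\xi_1,\pm\xi_2,\pm\xi_3$ are distinct modulo $1$. So the mean of $(u-\phi(\cdot-x_0))\overline{w_1}$ over $\R$ has modulus at least $1/(Ct)$, for all $x_0$ and all large $t$. After reversing $x$ and $t$, this proves (2). The open set $a^{-1}(I)$ contains a disc of admissible points, and this disc meets $N^{-1}\Z^2$ for all large $N$. For such $\xi$ the solution has period $2\pi N$. This proves (1).

Next take $\epsilon=T^{-5/4}$, and let $u_T$ be given by \eqref{E:restrict}. Then $u_T-\phi\in C([T_0,T];H^\infty(\R))$. Since $U_T(T)=\Ua(T)$ and $\Ua-\phi\in\cP^1$, Sobolev's inequality on $\T^3$ gives
\[
\|u_T(\cdot,T)-\phi\|_{H^{s'}(\R)}\leq C_{s'}\epsilon^{-1/2}T^{-3/4}=C_{s'}T^{-1/8}
\]
for every $s'$. Because $\xi_1\notin\Z$, the mode $w_1$ is not a multiple of $\phi'$ on $(-2\pi,2\pi)$. Hence there is $\theta^*$ such that $v_*(x):=U_1(x,\xi x+\theta^*)$ is not a multiple of $\phi'$ there. Choose $\theta^0=\theta^*-\Omega T_0$. By \eqref{E:expansion},
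\[
u_T(\cdot,T_0)=\phi+v_*/T_0+O(T_0^{-4/3})\qquad\text{on }(-2\pi,2\pi),
\]
uniformly in $T$. The translates of $\phi$ form a smooth embedded circle in $L^2(-2\pi,2\pi)$, and $v_*$ is not tangent to it at $\phi$. For a fixed large $T_0$, the distance from $u_T(\cdot,T_0)$ to this circle is therefore at least some $\varepsilon_0>0$, for all $T$. The solutions $u_T(-x,T-t)$, $0\leq t\leq T-T_0$, prove (3).
\end{proof}

\section{Adaptation to equations of Whitham type}\label{S:Whitham}

We return to \eqref{E:main} with a general symbol. Waves of period $2\pi/k$ reduce to those of period $2\pi$ if we replace $m$ by $m(k\,\cdot)$. This replaces $\cI$ by $k^{-2}\cI(k\,\cdot)$.

\begin{theorem}[Analytic dispersion]\label{T:general}
Let $m$ satisfy {\rm(M1)} and {\rm(M2)} and be analytic at the origin, with $m''(0)>0$. Suppose that $m$ is not a multiple of $\xi^2$, nor of $\delta\xi\coth(\delta\xi)-1$ for any $\delta>0$. Then for every $k$ outside a discrete subset of $(0,\infty)$, one of the following holds for the small waves of period $2\pi/k$:
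\begin{itemize}
\item[(1)] $\cI(k)<0$, and they are spectrally unstable;
\item[(2)] $\cI(k)>0$, they are linearly stable in the sense of Proposition~\ref{P:linear}, and, after the rescaling above, all conclusions of Theorem~\ref{T:main} hold.
\end{itemize}
The second case occurs for all sufficiently small $k$.
\end{theorem}

The first case is the modulational instability of \cite{HJ2}. The theorem covers the Whitham equation, with $\alpha=0$ in (M2). Indeed $\sqrt{\xi\tanh\xi}$ has a negative second derivative on $(0,\infty)$, being the geometric mean of $\xi$ and $\tanh\xi$.

\begin{proof}
Multiplying $u$ and $t$ by constants, we may assume $m(\xi)=\xi^2+\sum_{n\geq4}m_n\xi^n$, the sum being over even $n$. The functions $\cI$ and $\omega'\omega'''-3(\omega'')^2$ are analytic on $[0,\infty)$. Neither vanishes identically, since $\cI(0)=1/6$ and the second is $-90k^2+O(k^4)$.

Suppose that $\cI$ were constant. Then
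\begin{equation}\label{E:functional}
\Big(2-\frac{\omega''(k)}{6k}\Big)\big(m(2k)-m(k)\big)=\omega'(k).
\end{equation}
The coefficient of $k^n$ in this equation expresses
\[
\big(2^n-1-\tfrac12(n+1)(n+2)\big)m_n
\]
in terms of $m_4,\dots,m_{n-2}$. The factor is positive for $n\geq6$, so $m$ is determined by $m_4$. On the other hand, for $m=\xi\coth\xi-1$ we have $m(2k)-m(k)=k\tanh k$, and substitution gives $\cI\equiv1/2$. By scaling and analytic continuation in $\delta$, the germs
\[
3\delta^{-2}\big(\delta\xi\coth(\delta\xi)-1\big)=\xi^2-\tfrac1{15}\delta^2\xi^4+\cdots,\qquad\delta^2\in\R,
\]
solve \eqref{E:functional}. They realize every value of $m_4$, so $m$ is one of them. Those with $\delta^2<0$ have real poles, and those with $\delta^2\geq0$ are excluded by hypothesis. Thus $\cI$ is not constant.

It follows that $\cI$, $\cI'$ and $\omega'\omega'''-3(\omega'')^2$ are all nonzero, except on a set with no accumulation point in $[0,\infty)$. Take $k$ outside this set and rescale it to $1$. If $\cI(1)>0$, then (M3) holds and the proofs above apply. The first paragraph of the proof of Lemma~\ref{L:persistent} is not needed, since both sides of \eqref{E:persistent} are analytic on $\cC_0$. If $\cI(1)<0$ and $0<\beta\ll a\ll1$, then \eqref{E:PQR} shows that $PQ-R^2<0$ for all real $\sigma$ near $m'(1)$. The two eigenvalues of $\mathsf{M}$ near $m'(1)$ are then a nonreal conjugate pair, so $\cA$ has spectrum in the right half plane.
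\end{proof}

\appendix

\section{Proof of Lemma~\ref{L:weights}}\label{S:appendix}

Write $\zeta'=\zeta(\nu')$, and note that $|\zeta|\leq C|\nu|$. For $\rho\geq0$ the weight $\sW_\rho=\br{\zeta}^\rho\br{\nu}^r$ satisfies
\begin{multline}\label{E:weight}
\sW_\rho(\nu+\nu')+\br{\zeta}\,|\sW_\rho(\nu+\nu')-\sW_\rho(\nu)|\\
\leq C\sW_\rho(\nu)\br{\nu'}^{\rho+1}+C\sW_\rho(\nu')\br{\nu}^{\rho+1}.
\end{multline}
Indeed, if $|\nu'|\geq|\nu|/2$, the left side is at most $C\br{\zeta}^{\rho+1}\sW_\rho(\nu')$. If $|\nu'|<|\nu|/2$ and $|\zeta'|\geq|\zeta|/2$, it is at most $C\br{\zeta'}^{\rho+1}\br{\nu}^r$. In the remaining case we use the mean value theorem.

Since $r>r_1+4$, we have $|z|_{r_1+2}\leq C\|z\|$. Young's inequality and \eqref{E:weight}, with $\rho=r_1$ and $\rho=r_1-1$, give (E1) and
\begin{equation}\label{E:commutator}
\|[\sW,f]\bd z\|_{L^2}\leq C[f]\|z\|.
\end{equation}

For (E2), write
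\[
[\cA,\psi]f=i[\omega(\bD),\psi]f+(\bd\psi)(c-2\phi)f.
\]
The first bound follows from $\sW(\nu+\nu')\leq C\sW(\nu)\br{\nu'}^{r+r_1}$ and
\[
|\omega(\zeta+\zeta')-\omega(\zeta')|\leq C|\zeta|\br{\zeta'}^\alpha\qquad\text{for }|\zeta|\leq1/4.
\]
The second holds because the Fourier coefficients of $\phi'$ decay rapidly.

The operators $(\cA^*)^jL\cA^j$ and $\cA^*L\cA$ are finite sums of products of $\phi$ and $C^1$ multipliers in $\zeta$, of total order at most $2(r+r_1)$ and $2r_1$, respectively. Moreover
\begin{equation}\label{E:equivalent}
\sW\asymp\br{\zeta}^{r+r_1}+\br{(n,\lambda)}^r\br{\zeta}^{r_1}.
\end{equation}
Expanding $\phi$ in a Fourier series, we find that $S=\sW S^0\sW$, where $S^0$ is symmetric and has the symbol $\sum_{k\in\Z}e^{iky}\sigma_k(\nu)$ with
\[
|\sigma_k(\nu)|+\br{\zeta}|\nabla\sigma_k(\nu)|\leq C\br{k}^{-3},\qquad\nu\in\R^4.
\]
So $S^0$ and $[S^0,\bd]$ are bounded on $L^2$, which gives the first part of (E3). Distinguishing the cases $|\zeta'|\leq|\zeta|/2$ and $|\zeta'|>|\zeta|/2$, we also get
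\[
\br{\zeta}|\sigma_k(\nu+\nu')-\sigma_k(\nu)|\leq C\br{\nu'}\br{k}^{-3}.
\]
Hence $[S^0,f]\bd$ has norm at most $C|f|_1$ on $L^2$. With $Z=\sW z$, an integration by parts gives
\[
2(S^0Z,f\,\bd Z)=\big(([S^0,f]\bd+f[S^0,\bd]-(\bd f)S^0)Z,Z\big).
\]
This and \eqref{E:commutator} prove the second part of (E3).

Finally, at $a=0$ the operator $S$ is the multiplier
\[
\zeta^{2j}(m(\zeta)-m(1))^{2j+1}+\br{(n,\lambda)}^{2r}\zeta^2(m(\zeta)-m(1))^3.
\]
By (M1), (M2) and \eqref{E:equivalent}, it is at least $C^{-1}\sW^2-C\Theta^2$. For small $a$ the form $(Sz,z)$ differs from its value at $a=0$ by $O(a)\|z\|^2$. This proves (E4). \qed

\end{document}
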